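\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cube}{\mathsf{C}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Scaling relations for directed polymers]{Closing the polymer hierarchy: scaling relations for directed polymers in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Brownian directed polymer in a Gaussian environment that is white in time and has finite range in space, in any dimension and at any temperature. Its annealed endpoint correlations solve an infinite hierarchy, which Gu and Henderson closed by a factorization ansatz. We prove the relation that does hold between the first two levels. If $L_t$ is the width of the annealed density at time $t$, then two endpoints sampled in the same environment at a sufficiently later time $T$ are more than $L_t$ apart with probability $t/L_t^2$, up to powers of $\log T$. Up to logarithms, $L_t^2/t$ is also the standard deviation of the free energy, its scale of exponential concentration around the linear term, and the depth of the quenched log-density at distance $L_t$. This gives the droplet relation of Fisher and Huse and the KPZ relation at every scale, without assuming that any exponent exists. The main tool is a reverse Jensen inequality, obtained from Pr\'ekopa's theorem in the frame of the polymer.
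\end{abstract}

\maketitle

\section{Introduction}

Let $d\geq1$, let $\omega$ be a space-time white noise, and fix a real-valued $\phi\in C_c^\infty(\R^d)$. The environment $V=\phi*\omega$ is white in time and has spatial covariance $R(x)=\int\phi(x+y)\phi(y)\,dy$. We do not normalize $\phi$, so it includes the inverse temperature. For an independent Brownian motion $B$ started at the origin, set
\be\label{e.model}
\begin{split}
	&H_t(B)=\int_0^t\!\!\int\phi(B_s-y)\,\omega(ds,dy)-\frac{R(0)t}{2},
	\qquad Z_t=\E_B\big[e^{H_t(B)}\big],\\
	&\mu_t(dx)=q(t,x)\,dx=Z_t^{-1}\,\E_B\big[e^{H_t(B)}\1_{\{B_t\in dx\}}\big].
\end{split}
\ee
Here $\E_B$ averages over the path, and $\E$ will average over the noise. The objects of this paper are the correlation functions $Q_n(t,x_1,\dots,x_n)=\E\prod_jq(t,x_j)$ and the quantities
\[
	L_t^2=\int|x|^2Q_1(t,x)\,dx,\qquad D_t=\frac{L_t^2}{t},\qquad
	\gamma=\lim_{t\to\infty}\frac1t\,\E\log Z_t .
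\]
Thus $D_t$ is the effective diffusivity. It is always at least $d$.

\subsubsection*{The closure problem}
Gu and Henderson \cite{GH1} showed that the $Q_n$ solve a hierarchy whose first equation is
\[
	\partial_tQ_1=\tfrac12\Delta Q_1-\int Q_2(t,x,y)R(x-y)\,dy+\int Q_3(t,x,y,z)R(y-z)\,dy\,dz .
\]
In \cite{GH1,GH2} they replaced $Q_n$ by $Q_1^{\otimes n}$ and analyzed the resulting nonlocal reaction-diffusion equation. They left open how $Q_2$ is really related to $Q_1$, and pointed out that very little is known about the true model when $d\geq2$.

The physics literature has a precise proposal. Suppose that $L_t\sim t^\xi$ and that $\log Z_t$ fluctuates on the scale $t^\chi$. The KPZ relation is $\chi=2\xi-1$ \cite{HH,KPZ}. According to the droplet theory \cite{FH,HF}, the free energy rises by $r^{\chi/\xi}$ at distance $r$ from the favorite endpoint. A second endpoint at that distance then occurs only in exceptional environments, with probability $r^{-\chi/\xi}$. Finally, replica scaling \cite{Zhang} predicts that the growth rate of $\E Z_t^n$ exceeds $n\gamma$ by $n^{1/\chi}$ for small $n>0$.

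\subsubsection*{Earlier work}
Chatterjee \cite{Cha} proved the KPZ relation for first-passage percolation, assuming that the exponents exist in a strong sense that includes concentration at scale $t^\chi$. Auffinger and Damron \cite{AD} extended this conditional result to lattice polymers. Two unconditional results are close to ours. Basu, Sidoravicius and Sly \cite{BSS} proved concentration at the scale of the standard deviation and a version of the KPZ relation for rotationally invariant first-passage models in the plane, that is, with one transversal dimension. For a zero-temperature relative of \eqref{e.model}, Dembin, Elboim, Hadas and Peled \cite{DEHP} bounded the standard deviation of the ground energy on both sides by the heights of the minimizer over all dyadic scales.

Less is known about $Q_2$. At low temperature the endpoint is asymptotically purely atomic \cite{BC,BM}, and on the lattice it lies in a bounded region for a positive fraction of times \cite{BC}. These results give no rate. Finer information is available for exactly solvable models in $d=1$; see, for example, \cite{DZ}. We know of no published proof of the droplet relation for a model that is not exactly solvable.

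\subsubsection*{Rough description of the main results}
We prove the predictions above in every dimension and at every temperature, with $t^\chi$ replaced by $D_t$ and with logarithmic errors.
\begin{enumerate}[(1)]
\item The off-diagonal mass of $Q_2$ is determined by $Q_1$. Two endpoints are more than $L_t$ apart with probability $1/D_t$.
\item At every time, $\log Z_t$ has standard deviation $D_t$ and concentrates exponentially around $\gamma t$ on this scale.
\item The quenched mass outside the best ball of radius $L_t$ is $e^{-D_t}$, and $\E Z_t^n$ departs from $e^{n\gamma t}$ when $n$ reaches $1/D_t$.
\end{enumerate}

\subsection{Main results}

Constants depend only on $d$ and $\phi$.

\subsubsection{The relation between $Q_2$ and $Q_1$}

\begin{theorem}\label{t.closure}
There is $C>0$ such that, if $T\geq C$ and $1\leq t\leq T$, then
\be\label{e.closure}
	\frac{t}{C(\log T)^6}\leq\iint\min\{|x-y|^2,L_t^2\}\,Q_2(T,x,y)\,dx\,dy\leq Ct(\log T)^2 .
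\ee
If, in addition, $t\leq T/(C(\log T)^2)$, then
\be\label{e.droplet}
	\frac{1}{C(\log T)^8D_t}\leq\iint_{|x-y|>L_t}Q_2(T,x,y)\,dx\,dy\leq\frac{C(\log T)^2}{D_t}.
\ee
\end{theorem}

When $L_t=t^{\xi+o(1)}$ and $r=L_t$ is a power of $T$, the probability in \eqref{e.droplet} is $r^{-(2\xi-1)/\xi+o(1)}$. This is the droplet relation. Under the factorization ansatz the same probability would be of order one. Hence the ansatz fails by a factor of $D_t$, up to logarithms, at every intermediate scale.

The key step is the inequality
\be\label{e.reverse}
	\E\int\frac{\mu_t(dx)}{\int e^{\psi(y-x)}\mu_t(dy)}
	\leq\exp\Big(-\iint\psi(y-x)\,Q_2(t,x,y)\,dx\,dy\Big),
\ee
valid for every bounded measurable $\psi$. Jensen's inequality bounds the left side from below. The upper bound holds because the path and the environment seen from the path are jointly log-concave. The inequality lets us estimate $Q_2$ from a rare event. If a single region dominates all distant ones by a factor $e^\lambda$ with probability $p$, then two endpoints are far apart with probability at most $\lambda^{-1}\log(4/p)$. An event of polynomially small probability therefore costs only a logarithm.

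\subsubsection{The free energy}

\begin{theorem}\label{t.kpz}
There is $C>0$ such that, for all $t\geq C$,
\be\label{e.kpz}
	C^{-1}D_t\leq1+\sqrt{\Var\log Z_t}\leq C(\log t)^6D_t,
\ee
and, for all $\lambda\geq C$,
\be\label{e.conc}
	\Pb\big(|\log Z_t-\gamma t|\geq\lambda(\log t)^6D_t\big)\leq t^{-\lambda/C}.
\ee
\end{theorem}

The two sides of \eqref{e.kpz} are evaluated at the same time $t$. Consequently $\chi=2\xi-1$ holds for the upper exponents and for the lower exponents, and if either exponent exists then so does the other. Since \eqref{e.conc} is centered at $\gamma t$, it also bounds the nonrandom fluctuation $\gamma t-\E\log Z_t$ by the standard deviation, up to a logarithmic factor. The bound that follows from Gaussian concentration alone is about $\sqrt t$; compare \cite{AZ}. The first inequality in \eqref{e.kpz} is the easy direction, in the spirit of \cite{NP}.

\subsubsection{The quenched profile and the fractional moments}

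Define the gap at distance $r$ and the excess moment growth rate by
\[
	\cG_T(r)=-\log\min_{x}\mu_T\big(\{y:|y-x|>r\}\big),\qquad
	\Lambda(n)=\lim_{t\to\infty}\frac1t\log\E Z_t^n-n\gamma ,
\]
where $0<n\leq1$.

\begin{theorem}\label{t.profile}
There is $C>0$ with the following properties.
\begin{enumerate}[(i)]
\item If $T\geq C$, $1\leq t\leq T/(C(\log T)^2)$, and $\lambda\geq(\log T)^2$, then
\[
	\Pb\big(\cG_T(L_t)\leq\lambda\big)\leq\frac{C(\log T)^2\lambda}{D_t},\qquad
	\Pb\big(\cG_T(L_t)\geq\lambda\big)\leq4\exp\Big(-\frac{\lambda}{C(\log T)^8D_t}\Big).
\]
\item If $t\geq C$, then the first of the following inequalities holds, and so does the second when $D_t\geq C(\log t)^2$:
\[
	\Lambda\Big(\frac1{C(\log t)^5D_t}\Big)\leq\frac{C\log t}{t},\qquad
	\Lambda\Big(\frac{C\log t}{D_t}\Big)\geq\frac{\log t}{t}.
\]
\end{enumerate}
\end{theorem}

Our results have two limitations. First, they reduce all of these quantities to the single function $L_t$, but do not determine that function. In particular, we do not prove that $\xi$ exists or find its value. Second, we have not removed the logarithms, and those in Theorem~\ref{t.closure} depend on $T$, so one cannot send $T\to\infty$ with $t$ fixed.

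The theorems are deduced in Section~\ref{s.reduction} from three propositions. These are proved in Sections~\ref{s.logconcave}, \ref{s.concentration}, and~\ref{s.separation}.

\subsection{Notation}

The constants $C,c>0$ may change from line to line, and $a\lesssim b$ means $a\leq Cb$. For a probability measure $\nu$ and an event $\Gamma$ for the path, let
\[
	Z_u(\nu;\Gamma)=\E_B^\nu\big[e^{H_u(B)}\1_\Gamma\big],
\]
where $B_0$ has law $\nu$. We drop $\Gamma$ if there is no restriction, and write $x$ for $\delta_x$. Let $\cube_v=v+[-\frac12,\frac12)^d$. As a restriction, $\cube_v$ stands for $\{B_u\in\cube_v\}$. We put
\[
	X_u=\log Z_u-\gamma u,\qquad \sigma_u^2=\Var\log Z_u,
\]
and
\[
	\zeta_t(r)=\iint_{|x-y|>r}Q_2(t,x,y)\,dx\,dy,\qquad
	\Xi_t(r)=\iint\min\{|x-y|^2,r^2\}Q_2(t,x,y)\,dx\,dy .
\]
The following elementary bounds are used without comment. For $K\geq1$ and $r,r'>0$,
\[
	\zeta_t(r)\leq r^{-2}\Xi_t(r),\qquad \Xi_t(Kr)\leq K^2\Xi_t(r),\qquad
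	\Xi_t(r')\leq\Xi_t(r)+r'^2\zeta_t(r).
\]
Finally, $N$ denotes a standard normal random variable.

\section{The scaling relations}\label{s.reduction}

\subsection{Preliminaries}

The noise is stationary and independent over disjoint time intervals. Hence, given the noise up to time $s$, the ratio $Z_{s+u}(\nu)/Z_s(\nu)$ has the law of $Z_u(\nu_s)$, where $\nu_s$ is the normalized endpoint law at time $s$. The same holds with restrictions on the path. We call this the Markov property.

We have $\E Z_u(\nu;\Gamma)=\Pb_B^\nu(\Gamma)$. By Jensen's inequality,
\be\label{e.jensen}
	\log Z_t\geq\E_BH_t(B),
\ee
and the right side is Gaussian with mean $-R(0)t/2$ and variance at most $R(0)t$. The Markov property and Jensen's inequality show that $\E\log Z_t$ is superadditive. Thus $\gamma$ exists, $-R(0)/2\leq\gamma\leq0$, and $\E X_t\leq0$.

The next lemma is the well-known statistical tilt symmetry \cite{SVBO,FH}.

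\begin{lemma}\label{l.shear}
For all $t>0$,
\be\label{e.ward}
	\iint|x-y|^2Q_2(t,x,y)\,dx\,dy=2dt\qquad\text{and}\qquad d\leq D_t\leq d(1+8\sigma_t).
\ee
If $\nu$ is supported in $\cube_0$, then $Z_u(\nu;\cube_v)$ is stochastically bounded above and below by
\be\label{e.shear}
	\exp\Big(\frac{-|v|^2/2\pm\sqrt d\,|v|}{u}\Big)Z_u(\nu;\cube_0).
\ee
\end{lemma}

\begin{proof}
The sheared noise $\omega(s,y+sv/u)$ is again a white noise. By the Cameron--Martin formula, for $g\geq0$,
\[
	\E_B^\nu\big[e^{H_u}g(B_u)\big]\overset{\rm law}{=}
	\E_B^\nu\Big[e^{H_u}g(B_u+v)\,e^{-v\cdot(B_u-B_0)/u-|v|^2/2u}\Big].
\]
Taking $g=\1_{\cube_v}$ gives \eqref{e.shear}. Taking $g(x)=e^{\theta\cdot x}$ and $v=t\theta$ shows that
\[
	F(\theta)=\log\E_B\big[e^{H_t+\theta\cdot B_t}\big]-\tfrac12t|\theta|^2
\]
has the law of $\log Z_t$ for every $\theta$. Differentiate $\E F(\theta)$ twice at $0$, which is allowed because $Z_t^{\pm1}$ have all moments. We find that the covariance matrix of $\mu_t$ has mean $tI$. This gives the identity in \eqref{e.ward}, and also $L_t^2=dt+\E|m|^2$, where $m$ is the mean of $\mu_t$.

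For $a>0$, Jensen's inequality gives $\pm am_i\leq F(\pm ae_i)-F(0)+ta^2/2$. Hence $(\E m_i^2)^{1/2}\leq4\sigma_t/a+ta/2$. Optimizing in $a$ yields $\E m_i^2\leq8t\sigma_t$.
\end{proof}

\subsection{The three key estimates}

The first estimate is the source of \eqref{e.reverse}.

\begin{proposition}\label{p.logconcave}
For every $t>0$, the measure $Q_1(t,x)\,dx$ is log-concave, and \eqref{e.reverse} holds for every bounded measurable $\psi$.
\end{proposition}

We use \eqref{e.reverse} through two consequences. For $\lambda>0$ and $k\in\R^d$, let
\[
	J_t(\lambda,k)=\E\int_0^{2\pi}\log\Big(\int e^{\lambda\cos(k\cdot x+\varphi)}\mu_t(dx)\Big)\frac{d\varphi}{2\pi}.
\]
This is the free energy gained from a periodic terminal potential with a random phase.

\begin{lemma}\label{l.consequences}
For all $t,r,\lambda>0$ and $|k|\leq1/r$,
\begin{align}
	\Pb\big(\cG_t(r)\geq\lambda\big)&\leq4e^{-\lambda\zeta_t(2r)},\label{e.gap}\\
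	J_t(\lambda,k)&\leq\lambda\big(e^{2\lambda\Xi_t(r)/r^2}-1\big).\label{e.probe}
\end{align}
\end{lemma}

From now on we fix $T$, assumed larger than a constant, and write $\ell=\log T$ and $A=2d+10$. All quantities will be compared with a high quantile of the free energy. For $1\leq s\leq T$, define
\be\label{e.S}
	S(s)=\min\big\{y\geq\ell^2:\ \Pb(X_u>y)\leq T^{-A}\text{ for all }0\leq u\leq s\big\}.
\ee
The function $S$ is nondecreasing. Since $\E Z_u=1$, Markov's inequality gives
\be\label{e.Srange}
	\ell^2\leq S(s)\leq\ell^2+R(0)s/2\lesssim T,
\ee
as well as the following fact:
\be\label{e.spike}
	\text{if }S(s)\geq2\ell^2,\text{ then }\Pb\big(X_u>S(s)/2\big)>T^{-A}\text{ for some }u\in[1,s].
\ee
Indeed, some $u\leq s$ has this property by the definition of $S(s)$, and Markov's inequality rules out $u<1$.

We call a probability measure \emph{admissible} if it gives mass at least $1-e^{-T^2}$ to some ball of radius $T^2$. Let $t\leq T$. By \eqref{e.jensen}, $Z_t\geq e^{-CT}$ except with probability $e^{-T}$. Also, $Z_t(0;|B_t|>T^2)$ has mean at most $Ce^{-T^3/C}$. Therefore
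\be\label{e.admissible}
	\Pb(\mu_t\text{ is not admissible})\leq2e^{-T}.
\ee

The second estimate shows that the one quantile $S$ controls both tails of the free energy and the range of the path. Let $\Gamma_\rho=\{\sup_{u'\leq u}|B_{u'}-B_0|>\rho\}$.

\begin{proposition}\label{p.concentration}
Let $1\leq s\leq T$, $S=S(s)$, and $n=\ell/S$.
\begin{enumerate}[(i)]
\item If $0\leq u\leq s$ and $\nu$ is admissible, then $\E Z_u(\nu)^n\leq T^3e^{n\gamma u}$.
\item If $K\geq1$ and $u\leq Ks$, then $\E e^{nX_u}\leq T^{CK}$. In particular, $S(Ks)\lesssim KS(s)$ whenever $Ks\leq T$.
\item If $1\leq u\leq s$, then $\Pb(|X_u|\geq kS)\leq T^{-k/2}$ for all $k\geq C$. Moreover, for all $x,v\in\R^d$,
\[
	\E\log Z_u(x;\cube_{x+v})\geq\gamma u-CS-|v|^2/u .
\]
\item For each $b>0$ there is $K\geq1$ with the following property, once $T$ is large in terms of $b$. If $\rho=K\sqrt{sS}$, $1\leq u\leq s$, and $\nu$ is admissible, then
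\[
	\Pb\big(Z_u(\nu;\Gamma_\rho)>e^{\gamma u}\big)\leq T^{-b}.
\]
\end{enumerate}
\end{proposition}

The third estimate is \eqref{e.closure} with $L_s$ replaced by
\[
	r(s)=\sqrt{sS(s)}.
\]

\begin{proposition}\label{p.separation}
For $1\leq s\leq t\leq T$, we have $s\lesssim\Xi_t(r(s))\lesssim\ell^2s$.
\end{proposition}

\subsection{The proofs of the theorems}

We first identify $S$ with the diffusivity.

\begin{lemma}\label{l.SD}
For $1\leq t\leq T$, we have $D_t\lesssim1+\sigma_t\lesssim S(t)\lesssim\ell^6D_t$.
\end{lemma}

\begin{proof}
The first inequality is in \eqref{e.ward}, and the second follows from Proposition~\ref{p.concentration}(iii). In particular, $L_t^2\lesssim T^2$.

For the third, let $s=t/(C_1\ell^2)$ with $C_1$ large. If $s<1$, then $S(t)\lesssim\ell^2$ by \eqref{e.Srange}, and we are done because $D_t\geq d$. Otherwise, Proposition~\ref{p.separation} gives
\[
	\Xi_t(r(s))\leq t/2\qquad\text{and}\qquad\zeta_t(r(s))\lesssim\ell^2/S(s).
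\]
Since $Q_1$ is log-concave, Borell's lemma \cite{Borell} gives $\int_{|x|>kL_t}Q_1\,dx\leq Ce^{-ck}$ for all $k>0$. Hence, with $\bar r=C_2\ell L_t$ and $C_2$ large,
\[
	\iint_{|x-y|>\bar r}|x-y|^2Q_2\,dx\,dy\leq8\int_{|x|>\bar r/2}|x|^2Q_1\,dx\leq\tfrac12 .
\]
The identity in \eqref{e.ward} now yields
\[
	2dt\leq\Xi_t(r(s))+\bar r^2\zeta_t(r(s))+\tfrac12\leq t+\frac{C\ell^4L_t^2}{S(s)}.
\]
Thus $S(s)\lesssim\ell^4D_t$. By Proposition~\ref{p.concentration}(ii), $S(t)\lesssim\ell^2S(s)$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.kpz}]
Take $T=t$, and combine Lemma~\ref{l.SD} with Proposition~\ref{p.concentration}(iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.closure}]
By Lemma~\ref{l.SD}, $L_t^2\lesssim r(t)^2\lesssim\ell^6L_t^2$. Hence \eqref{e.closure} follows from Proposition~\ref{p.separation}, and it implies the upper bound in \eqref{e.droplet}.

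For the lower bound, let $t'=C_3\ell^2t$, which is at most $T$ by assumption. If $C_3$ is large, then $\Xi_T(r(t'))\geq ct'\geq2\,\Xi_T(2L_t)$. It follows that $r(t')^2\zeta_T(2L_t)\gtrsim t'$. By Proposition~\ref{p.concentration}(ii) and Lemma~\ref{l.SD},
\be\label{e.zetalower}
	\zeta_T(L_t)\geq\zeta_T(2L_t)\gtrsim\frac1{S(t')}\gtrsim\frac1{\ell^2S(t)}\gtrsim\frac1{\ell^8D_t}.
\ee
This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.profile}]
The second bound in (i) follows from \eqref{e.gap} and \eqref{e.zetalower}.

For the first bound, we may assume that $\lambda\leq cD_t/\ell^2$ with $c$ small. Then $\lambda\lesssim T$, and $r=L_t$ is large. Let $E$ be the event that $\mu_T$ is admissible and $\cG_T(r)\leq\lambda$. On $E$, some unit cube $\cube_{v_1}$ has mass at least $cT^{-2d}$. The complement of the ball of radius $r$ around $v_1$ has mass at least $e^{-\lambda}$. So a second cube $\cube_{v_2}$, with $|v_2-v_1|\geq r/2$, has mass at least $cT^{-2d}e^{-\lambda}$. Both masses exceed $e^{-2\lambda}$. For $|k|\leq1/r$ and $\lambda'>0$, we deduce that
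\[
	\log\int e^{\lambda'\cos(k\cdot x+\varphi)}\mu_T(dx)\geq\lambda'\max_{i=1,2}\cos(k\cdot v_i+\varphi)-\frac{\lambda'\sqrt d}{r}-2\lambda .
\]
The average of the maximum over $\varphi$ is $\frac2\pi|\sin(k\cdot(v_2-v_1)/2)|$. Its further average over $|k|\leq1/r$ is at least a constant $c_0>0$. With $\lambda'=6\lambda/c_0$, the average of the left side is therefore at least $\lambda$ on $E$. It is always nonnegative, by Jensen's inequality. Using \eqref{e.probe} and \eqref{e.closure},
\[
	\lambda\,\Pb(E)\leq\lambda'\big(e^{C\lambda'\ell^2/D_t}-1\big)\lesssim\frac{\lambda^2\ell^2}{D_t}.
\]
Together with \eqref{e.admissible}, this proves (i).

We turn to (ii), and take $T=t$. For $n\leq1$, concavity gives $\E Z_u(\nu)^n\geq\E Z_u^n$. Hence $\E e^{nX_u}$ is supermultiplicative in $u$, and
\[
	\Lambda(n)=\sup_{u>0}\frac1u\log\E e^{nX_u}.
\]
By Jensen's and H\"older's inequalities, $\Lambda$ is nonnegative and nondecreasing. Sending $K\to\infty$ in Proposition~\ref{p.concentration}(ii) gives $\Lambda(\ell/S(t))\lesssim\ell/t$. By Lemma~\ref{l.SD}, this is the first claim.

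If $D_t\geq C\ell^2$, then $S(t)\geq2\ell^2$. For $u$ as in \eqref{e.spike} and $n=2(A+1)\ell/S(t)$, we have $\E e^{nX_u}\geq T$. Hence $\Lambda(n)\geq\ell/t$. Since $n\lesssim\ell/D_t$, the second claim follows.
\end{proof}

\section{Log-concavity in the frame of the polymer}\label{s.logconcave}

We use Pr\'ekopa's theorem \cite{Prekopa} in the form due to Borell \cite{Borell}. Let $m$ be Lebesgue measure on a Euclidean space $\mathsf E$, or a Gaussian measure on a separable Fr\'echet space $\mathsf E$. If $F:\R^j\times\mathsf E\to[0,\infty)$ is Borel and log-concave, then $\int F(\cdot,e)\,m(de)$ is log-concave. We write $\Psi(\psi)$ for the left side of \eqref{e.reverse}.

\begin{proof}[Proof of Proposition~\ref{p.logconcave}]
We first discretize time. Let $t_j=jt/M$ and
\[
	V_j(x)=\int_{t_{j-1}}^{t_j}\!\int\phi(x-y)\,\omega(ds,dy),\qquad j=1,\dots,M.
\]
These are independent, stationary, continuous Gaussian fields. Replace $H_t(B)$ by $H_t^M(B)=\sum_jV_j(B_{t_j})-R(0)t/2$. The polymer law of $x=(B_{t_1},\dots,B_{t_M})$ then has density proportional to
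\[
	\exp\Big(\sum_jV_j(x_j)-\tfrac12\mathcal A(x,x)\Big),\qquad
	\mathcal A(x,z)=\frac Mt\sum_j(x_j-x_{j-1})\cdot(z_j-z_{j-1}),
\]
where $x_0=z_0=0$. For this model and $\theta\in\R$, write the second path as $x+z$. This gives
\[
	\Psi^M(\theta\psi)=\int\E\,
	\frac{e^{\sum_jV_j(x_j)}}{\int e^{\sum_jV_j(x_j+z_j)-\mathcal A(x,z)-\frac12\mathcal A(z,z)+\theta\psi(z_M)}\,dz}\,dx .
\]
The factor $e^{-\mathcal A(x,x)/2}$ has cancelled. For each fixed $x$, the fields $V_j(x_j+\cdot)$ have the same joint law as the $V_j$. So the expectation equals
\[
	F(x,\theta)=\E\exp\Big(\sum_jV_j(0)-\log\int e^{\sum_jV_j(z_j)-\mathcal A(x,z)-\frac12\mathcal A(z,z)+\theta\psi(z_M)}\,dz\Big).
\]
For each $z$, the inner exponent is affine in $(V,x,\theta)$. By H\"older's inequality, the logarithm is jointly convex in these variables. Pr\'ekopa's theorem shows that $F$ is log-concave.

The function $F(\cdot,0)$ is the annealed density of the path. Hence its marginal in $x_M$ is log-concave. Also, $\log\Psi^M(\theta\psi)=\log\int F(x,\theta)\,dx$ is concave in $\theta$. It vanishes at $\theta=0$, and its derivative there is $-\iint\psi(y-x)Q_2^M$. A concave function lies below its tangent, so setting $\theta=1$ gives \eqref{e.reverse} for the discretized model.

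As $M\to\infty$, $H_t^M\to H_t$ in $L^2(\Pb\otimes\Pb_B)$, and the exponentials are bounded in $L^2$. Thus $\E\,\E_B|e^{H_t^M}-e^{H_t}|\to0$. It follows that $\mu_t^M\to\mu_t$ in total variation, in probability. Both conclusions pass to the limit.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.consequences}]
For \eqref{e.gap}, we may assume that $\lambda\geq\log2$. Take $\psi(z)=\lambda\1_{\{|z|>2r\}}$. If $\cG_t(r)\geq\lambda$, then some ball of radius $r$ has mass at least $1-e^{-\lambda}\geq1/2$. For $x$ in this ball, $\int e^{\psi(y-x)}\mu_t(dy)\leq2$. Hence $\Psi(\psi)\geq\frac14\Pb(\cG_t(r)\geq\lambda)$, and \eqref{e.reverse} gives the claim.

For \eqref{e.probe}, let $\psi_\vartheta(z)=\lambda\cos(k\cdot z+\vartheta)-\lambda\cos\vartheta$ and
\[
	\varepsilon=\iint\big(1-\cos(k\cdot(y-x))\big)Q_2(t,x,y)\,dx\,dy\leq\frac{2\,\Xi_t(r)}{r^2}.
\]
Since $Q_2$ is symmetric, \eqref{e.reverse} gives $\Psi(\psi_\vartheta)\leq e^{\lambda\varepsilon\cos\vartheta}\leq e^{\lambda\varepsilon}$. For bounded periodic $g$, the substitution $\vartheta=k\cdot x+\varphi$ shows that
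\[
	\E\int_0^{2\pi}\frac{\int g(k\cdot x+\varphi)\,e^{\lambda\cos(k\cdot x+\varphi)}\mu_t(dx)}{\int e^{\lambda\cos(k\cdot y+\varphi)}\mu_t(dy)}\,\frac{d\varphi}{2\pi}
	=\int_0^{2\pi}g(\vartheta)\Psi(\psi_\vartheta)\,\frac{d\vartheta}{2\pi}.
\]
Taking $g=1+\cos$, we obtain $1+\partial_\lambda J_t\leq e^{\lambda\varepsilon}$. The function $J_t$ is convex in $\lambda$ and vanishes at $0$, so $J_t\leq\lambda\,\partial_\lambda J_t$. This proves \eqref{e.probe}.
\end{proof}

\section{Concentration at the scale $S$}\label{s.concentration}

In this section we prove Proposition~\ref{p.concentration}. Throughout, $S=S(s)$ and $n=\ell/S$. By \eqref{e.Srange},
\[
	\frac1{CT}\leq n\leq\frac1\ell .
\]
We use $(a+b)^n\leq a^n+b^n$ freely. Factors $T^C$ in a partition function are harmless because $S\geq\ell^2$.

\subsection{Two lemmas}

The first lemma is a standard consequence of Ehrhard's inequality. Its use for lower tails of convex functions follows Paouris and Valettas \cite{PV}.

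\begin{lemma}\label{l.ehrhard}
If $\Pb_B^\nu(\Gamma)>0$, then $\log Z_u(\nu;\Gamma)$ has the law of $\kappa(N)$ for a convex nondecreasing function $\kappa$.
\end{lemma}

\begin{proof}
Let $Y$ be a convex function of finitely many independent standard normal variables, and let $\Phi$ be the normal distribution function. Ehrhard's inequality \cite{Ehrhard} says that $y\mapsto\Phi^{-1}(\Pb(Y\leq y))$ is concave. Its inverse $\kappa$ is convex and nondecreasing, and $\kappa(N)$ has the law of $Y$.

Now expand $\omega$ in an orthonormal basis. The conditional expectation of $\log Z_u(\nu;\Gamma)$ given the first $M$ coefficients is a convex function of them, and it converges in $L^1$ as $M\to\infty$. The quantile functions converge, and convexity passes to the limit.
\end{proof}

The second lemma compares a general starting law with a point.

\begin{lemma}\label{l.compare}
If $\nu$ is supported in $\{|x|\leq2T^2\}$, $1\leq u\leq T$, and $y\geq-T^2$, then
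\[
	\Pb\big(\log Z_u(\nu)>y+\ell^2\big)\lesssim T^{2d}\,\Pb(\log Z_u>y)+e^{-\ell^2/2}.
\]
\end{lemma}

\begin{proof}
Let $g(x)$ be the partition function for the time interval $[1,u]$ started from $x$, and let $p$ be the standard Gaussian density. Given $g$, the mean of $Z_u(\nu)$ is $\int(p*\nu)g$. Hence, except with probability $e^{-\ell^2/2}$,
\[
	Z_u(\nu)\leq e^{\ell^2/2}\Big(\sum_{v\in\Z^d,\,|v|\leq4T^2}\int_{\cube_v}g+\int_{|x|>3T^2}(p*\nu)g\Big).
\]
The last integral has mean at most $e^{-T^3}$. So it exceeds $e^y$ with probability at most $e^{T^2-T^3}$.

Given $g$, the variable $Z_u(v)$ has mean at least $c\int_{\cube_v}g$. Its second moment is at most $e^{R(0)}$ times the square of its mean. By the Paley--Zygmund inequality,
\[
	\Pb\Big(\int_{\cube_v}g>Ce^y\Big)\lesssim\Pb(Z_u>e^y).
\]
A union bound over $v$ finishes the proof, since $CT^{2d}\leq e^{\ell^2/2}$.
\end{proof}

\subsection{The upper tail: parts (i) and (ii)}

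The idea is that a very large deviation must contain many consecutive deviations of size $S$.

\begin{proof}[Proof of Proposition~\ref{p.concentration}(i)]
Let $\hat Z_u(\nu)$ count only the paths with $|B_j|\leq2T^2$ at all integer times $j\leq u$. Put $Y_u=\log\hat Z_u(\nu)-\gamma u$. Let $\mathcal M$ be the supremum of $\E e^{nY_u}$ over $u\leq s$ and over $\nu$ supported in $\{|x|\leq2T^2\}$. It is finite by Jensen's inequality.

Fix such $u$ and $\nu$, and let $\tau$ be the first integer $j$ with $Y_j>2S$. For integers $1\leq j\leq s$, Lemma~\ref{l.compare} and \eqref{e.S} give $\Pb(Y_j>2S)\lesssim T^{-10}$. For $j\leq u'\leq j+1$, Jensen's inequality shows that the conditional mean of $e^{2n(Y_{u'}-Y_j)}$, given the noise up to time $j$, is at most $C$. Since $e^{2nS}=T^2$, we obtain $\E[e^{nY_u};\tau>u]\lesssim T^2$. By the Cauchy--Schwarz inequality,
\[
	\E[e^{nY_\tau};\tau\leq u]\leq T^2\sum_{1\leq j\leq u}\E\big[e^{n(Y_j-Y_{j-1})};Y_j>2S\big]\leq CT^3T^{-5}\leq\tfrac12 .
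\]
The endpoint law at time $\tau$ is again supported in $\{|x|\leq2T^2\}$. The Markov property thus gives $\mathcal M\leq CT^2+\mathcal M/2$, and so $\mathcal M\lesssim T^2$.

Now let $\nu$ be admissible. By stationarity, we may center its ball at the origin. The paths that start outside this ball, or are removed in $\hat Z_u$, contribute a term with mean at most $2e^{-T^2}$. The $n$th moment of this term is at most $(2e^{-T^2})^n\leq e^{n\gamma u}$. The claim follows.
\end{proof}

For the next two parts we use the coarse graining of Comets and Vargas \cite{CV}. For $m\in\{n/2,n\}$ and $u\leq s$, define
\[
	\cN_m(u)=\sup_\nu\sum_{v\in\Z^d}\E Z_u(\nu;\cube_v)^m,
\]
where $\nu$ runs over the probability measures on $\cube_0$. By the Markov property,
\be\label{e.submult}
	\E Z_{u_1+\dots+u_k}^m\leq\cN_m(u_1)\cdots\cN_m(u_k).
\ee
By Jensen's inequality, the cubes with $|v|>T^2$ contribute at most
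\[
	\sum_{|v|>T^2}\big(Ce^{-|v|^2/CT}\big)^m\leq T^Ce^{-T^2/C}.
\]
Therefore
\be\label{e.N}
	\cN_m(u)\leq CT^{2d}\sup_\nu\E Z_u(\nu)^m+e^{-T}e^{m\gamma u}.
\ee

\begin{proof}[Proof of Proposition~\ref{p.concentration}(ii)]
Write $u$ as a sum of $\lceil K\rceil$ numbers, each at most $s$. Part (i), \eqref{e.submult}, and \eqref{e.N} give $\E e^{nX_u}\leq T^{CK}$. Then Markov's inequality yields $\Pb(X_u>(CK+A)S)\leq T^{-A}$, which is the bound on $S(Ks)$.
\end{proof}

\subsection{The lower tail: part (iii)}

\begin{proof}[Proof of Proposition~\ref{p.concentration}(iii)]
By part (i),
\be\label{e.upper}
	\Pb(X_u\geq kS)\leq T^{3-k}.
\ee
Let $U=\log Z_u(0;\cube_0)-\gamma u$, so that $U\leq X_u$. We first show that, for some $C_4$,
\be\label{e.weak}
	\Pb(U>-C_4S)\geq T^{-C_4}.
\ee

By Jensen's inequality and \eqref{e.submult}, $\exp(m\E\log Z_{ku})\leq\cN_m(u)^k$. Sending $k\to\infty$ gives $\cN_m(u)\geq e^{m\gamma u}$. Take $m=n/2$. By \eqref{e.N}, some $\nu$ on $\cube_0$ satisfies
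\[
	\E Z_u(\nu)^{n/2}\geq cT^{-2d}e^{n\gamma u/2}.
\]
Part (i) bounds the second moment of $Z_u(\nu)^{n/2}$. The Paley--Zygmund inequality then gives $\Pb(\log Z_u(\nu)\geq\gamma u-CS)\geq T^{-C}$. By Lemma~\ref{l.compare}, after increasing $C$, we have $\Pb(X_u>-CS)\geq T^{-C}$.

The cubes with $|v|>T^2$ contribute to $Z_u$ a term with mean at most $e^{-T^2}$. So, after increasing $C$ again, a single $v$ satisfies
\[
	\Pb\big(\log Z_u(0;\cube_v)>\gamma u-CS\big)\geq T^{-C}.
\]
Since $u\geq1$, the prefactor in \eqref{e.shear} is at most $e^{d/2}$. This proves \eqref{e.weak}.

Now write $U=\kappa(N)$ in law, as in Lemma~\ref{l.ehrhard}, and let $z=\sqrt{2C_4\ell}$. Since $\Pb(N>z)<T^{-C_4}$, \eqref{e.weak} forces $\kappa(z)>-C_4S$. Since $\Pb(N\geq2z)\geq T^{-C}$, \eqref{e.upper} forces $\kappa(2z)\leq CS$. By convexity, for $w\leq z$,
\[
	\kappa(w)\geq\kappa(z)-\frac{z-w}{z}\big(\kappa(2z)-\kappa(z)\big)\geq-CS\Big(1+\frac{|w|}{z}\Big).
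\]
Thus $\E U\geq-CS$, and $\Pb(U\leq-kS)\leq T^{-ck^2}$ for $k\geq C$. The second bound and \eqref{e.upper} give the tail estimate for $X_u$. The first bound and \eqref{e.shear} give the estimate on the mean.
\end{proof}

\subsection{The range of the path: part (iv)}

\begin{proof}[Proof of Proposition~\ref{p.concentration}(iv)]
We bound the $n$th moment. The part of $\nu$ outside its ball contributes at most $e^{-nT^2}\leq T^{-b-1}e^{n\gamma u}$. At the cost of a factor $CT^{2d}$, we may therefore assume that $\nu$ is supported in $\cube_0$. Note that $\ell\leq\rho\leq T^2$.

Consider the grid of times $0,1,\dots,\lfloor u\rfloor,u$. On $\Gamma_\rho$ one of two things happens.

In the first case, $|B_j|>\rho/3$ at a grid time $j\geq1$. We sum over $j$ and over the cube that contains $B_j$. By \eqref{e.shear} and two applications of part (i), the contribution is at most
\[
	\sum_j\sum_{|v|\geq\rho/4}e^{-n|v|^2/4s}\,T^6e^{n\gamma u}\leq T^Ce^{-n\rho^2/128s}e^{n\gamma u}.
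\]

In the second case, $|B_j|\leq\rho/3$ at all grid times, and the path moves by more than $\rho/3$ within one grid interval. The restricted endpoint laws at both ends of this interval are admissible. We apply part (i) before and after the interval, and Jensen's inequality on it. Summing over the interval, the contribution is at most $CT^7e^{-n\rho^2/C}e^{n\gamma u}$.

Since $n\rho^2/s=K^2\ell$, the total is at most $T^{-b}e^{n\gamma u}$ when $K$ is large. Markov's inequality concludes the proof.
\end{proof}

\section{The separation of two endpoints}\label{s.separation}

It remains to prove Proposition~\ref{p.separation}. Fix $1\leq s\leq t\leq T$ and write $S=S(s)$.

\subsection{The upper bound}

The main step is the following lemma. Its proof is the only place where we use that the environment has finite range.

\begin{lemma}\label{l.ties}
There is a constant $K_0$ such that $\zeta_t(K_0r(s))\lesssim\ell^2/S(s)$.
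\end{lemma}

\begin{proof}
The bound is trivial if $S<2\ell^2$, so assume otherwise and take $u$ from \eqref{e.spike}. We show that, with polynomially small probability, the noise in the last $u$ units of time makes one region dominate. We then apply \eqref{e.gap}.

\smallskip
\noindent\textbf{Step 1: a larger deviation.}
Write $X_u=\kappa(N)$ in law, and let $z=\sqrt{2A\ell}$. By Jensen's inequality, $\kappa(0)\leq\E X_u\leq0$. By \eqref{e.spike}, $\kappa(z)>S/2$. Convexity gives $\kappa(14z)\geq7S$, and hence
\be\label{e.p}
	\Pb(X_u\geq7S)\geq\Pb(N\geq14z)\geq p:=T^{-200A}.
\ee
Let $\rho=Kr(s)$, where $K$ is given by Proposition~\ref{p.concentration}(iv) with $b=200A+1$.

\smallskip
\noindent\textbf{Step 2: placing the deviation.}
Condition on the noise up to time $t-u$, and suppose that $\nu=\mu_{t-u}$ is admissible. Choose a cube with $\nu(\cube_v)\geq cT^{-2d}$, and let $\nu'$ be $\nu$ conditioned on it. Below, $Z_u$ is built from the noise on $[t-u,t]$.

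The random number $\nu'(\{x:Z_u(x)\geq e^{\gamma u+7S}\})$ lies in $[0,1]$. By \eqref{e.p}, its mean is at least $p$. So it is at least $p/2$ with probability at least $p/2$, and then $Z_u(\nu')\geq\frac p2e^{\gamma u+7S}$. Let $Z^{\rm in}=Z_u(\nu';\Gamma_\rho^c)$. By Proposition~\ref{p.concentration}(iv),
\be\label{e.in}
	\Pb\Big(Z^{\rm in}\geq\frac p4e^{\gamma u+7S}\Big)\geq\frac p4 .
\ee

\smallskip
\noindent\textbf{Step 3: the competitors.}
Let
\[
	Z^{\rm out}=Z_u\big(\nu;\Gamma_\rho^c\cap\{|B_u-v|>5\rho\}\big).
\]
By Proposition~\ref{p.concentration}(i), $Z^{\rm out}\leq e^{\gamma u+4S}$ with probability at least $1-1/T$. The paths in $Z^{\rm out}$ stay at distance more than $3\rho$ from $v$. The paths in $Z^{\rm in}$ stay within $\rho+\sqrt d$ of $v$. Since $\phi$ has compact support and $\rho\geq\ell$, the two variables are independent.

Also, $Z_u(\nu;\Gamma_\rho)\leq e^{\gamma u}$ except with probability $p/T$. Hence these two upper bounds and the event in \eqref{e.in} hold together with conditional probability at least $p/10$. When they do,
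\[
	\mu_t\big(\{|x-v|>5\rho\}\big)\leq\frac{Z^{\rm out}+Z_u(\nu;\Gamma_\rho)}{\nu(\cube_v)\,Z^{\rm in}}\leq T^Ce^{-3S}\leq e^{-2S}.
\]

\smallskip
\noindent\textbf{Step 4: conclusion.}
In view of \eqref{e.admissible}, we have shown that $\Pb(\cG_t(5\rho)\geq2S)\geq p/20$. By \eqref{e.gap},
\[
	\frac p{20}\leq4e^{-2S\zeta_t(10\rho)}.
\]
Thus $\zeta_t(10\rho)\lesssim\ell/S$, and the lemma holds with $K_0=10K$.
\end{proof}

\begin{proof}[Proof of the upper bound in Proposition~\ref{p.separation}]
Let $s_j=2^{-j}s$, and choose $I$ so that $1\leq s_I<2$. For $j<I$, Lemma~\ref{l.ties} and Proposition~\ref{p.concentration}(ii) give
\[
	\Xi_t(K_0r(s_j))-\Xi_t(K_0r(s_{j+1}))\lesssim r(s_j)^2\frac{\ell^2}{S(s_{j+1})}\lesssim\ell^2s_j .
\]
By \eqref{e.Srange}, $\Xi_t(K_0r(s_I))\lesssim r(s_I)^2\lesssim\ell^2$. Summing over $j$ yields $\Xi_t(r(s))\lesssim\ell^2s$.
\end{proof}

\subsection{The lower bound}

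We show that a periodic potential of amplitude $CS$ and period $2\pi r(s)$ draws the endpoint to its crests. By \eqref{e.probe}, this is impossible unless separated endpoints are frequent enough.

\begin{proof}[Proof of the lower bound in Proposition~\ref{p.separation}]
Let $r=r(s)$ and $k=e_1/r$. Fix $\varphi$, and set $W(x)=\lambda\cos(k\cdot x+\varphi)$. Condition on the noise up to time $t-s$, and let $\nu=\mu_{t-s}$. In terms of the noise on $[t-s,t]$,
\be\label{e.split}
	\log\int e^W\,d\mu_t=\log\E_B^\nu\big[e^{H_s(B)+W(B_s)}\big]-\log Z_s(\nu).
\ee

For each $x$, there is $v$ with $|v|\leq\pi r$ and $W(x+v)=\lambda$. Since $r\geq\ell$, we have $W\geq3\lambda/4$ on $\cube_{x+v}$. Apply Jensen's inequality in the starting point, and then Proposition~\ref{p.concentration}(iii). Because $r^2/s=S$, the first term on the right of \eqref{e.split} has conditional mean at least $3\lambda/4+\gamma s-CS$.

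If $\nu$ is admissible, Proposition~\ref{p.concentration}(i) bounds the conditional mean of $\log Z_s(\nu)$ by $\gamma s+3S$. In any case, this mean is at most $0\leq\gamma s+CT$. Using \eqref{e.admissible} and averaging over $\varphi$, we find
\[
	J_t(\lambda,k)\geq\tfrac34\lambda-C_5S .
\]
Choose $\lambda=4C_5S$. Then $J_t(\lambda,k)\geq\lambda/2$, and \eqref{e.probe} gives $e^{2\lambda\Xi_t(r)/r^2}\geq3/2$. Therefore $\Xi_t(r)\gtrsim r^2/S=s$.
\end{proof}

\end{document}
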